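\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\n}{\mathrm{n}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\Deff}{\mathsf{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}

\title[Residual diffusivity of chaotic periodic flows]{Residual diffusivity of chaotic periodic flows, and application to homogenization of advection--diffusion equations}
\author{Claude}
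\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a chaotic, periodic, incompressible flow can have residual diffusivity: its effective diffusivity converges to a finite positive definite matrix as the molecular diffusivity tends to zero. We obtain this, with an algebraic rate, for a steady ergodic flow of class $C^\infty$ in three dimensions and for a time-periodic Lipschitz flow in the plane. In both cases the limit is the diffusivity of the flow without noise.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Let $u$ be a periodic, divergence-free velocity field with mean $\bar u$, and for $\kappa>0$ consider the diffusion
\begin{equation}\label{SDE}
\D X^\kappa(t)\,=\,u\bigl(X^\kappa(t),t\bigr)\,\D t+\sqrt{2\kappa}\,\D W(t)\,,
\end{equation}
where $W$ is a standard Brownian motion. We deal with the two simplest settings in which the flow of $u$ can be chaotic: steady fields on $\R^3$ and time-periodic fields on $\R^2$. By the classical functional CLT \cite{BLP,Bha}, the process $\varepsilon X^\kappa(t/\varepsilon^2)-\bar u t/\varepsilon$ converges as $\varepsilon\to0$ to a Brownian motion with covariance $2\Deff^\kappa$. The matrix $\Deff^\kappa$ is the \emph{effective diffusivity}.

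It has long been expected that, for a chaotic flow, $\Deff^\kappa$ can have a finite non-zero limit as $\kappa\to0$. This is called \emph{residual diffusivity}. Our goal is to prove that it occurs. We construct ergodic flows of positive entropy for which
\begin{equation}\label{main}
|\Deff^\kappa-\Deff^0|\,\le\,C\kappa^{c}\,,\qquad 0<\kappa\le1/2\,,
\end{equation}
where $c>0$, the matrix $\Deff^0$ is positive definite, and $2\Deff^0$ is the covariance in the CLT for the flow without noise. The first flow is steady, three-dimensional and of class $C^\infty$ (Theorem \ref{T3D}). The second is planar, time-periodic and Lipschitz (Theorem \ref{T2D}). Both results follow from a general convergence theorem (Theorem \ref{Tmain}).

Our argument has features in common with the approach of Sandri\'c and Valenti\'c \cite{SV} to periodic diffusions whose noise vanishes on a part of the cell. There, the drift makes up for the missing ellipticity by carrying the process to where the noise acts. This bounds the corrector $\beta$, defined as a time integral of the semigroup, but not its derivatives. The variance of the corrector martingale is therefore computed by pairing $\beta$ with the drift.

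In \eqref{SDE} ellipticity is lost everywhere as $\kappa\to0$, and $\|\nabla\beta\|_2$ must be of order $\kappa^{-1/2}$ if \eqref{main} is to hold. As in \cite{SV}, we work with the size of $\beta$ and with its classical pairing with the drift. The noise now acts at small scales, and a hyperbolic drift carries every function to those scales. We use this to show that $\beta$, in a weighted $L^2$ norm, grows more slowly than any power of $1/\kappa$ (Proposition \ref{Psize}). We then show that $\beta$ is regular in the single direction contracted by the flow (Proposition \ref{Pstable}). These two facts are enough to pass to the limit in the pairing.

\subsection{Literature review}
The behaviour of $\Deff^\kappa$ for small $\kappa$ is a central question in turbulent transport; see the survey \cite{MK}. In general it lies between $\kappa$ and a multiple of $1/\kappa$ \cite{AM}. Shear flows attain the upper bound, while steady cellular flows give the order $\sqrt\kappa$ \cite{FP,Kor}. These flows are integrable. For chaotic flows, residual diffusivity was observed numerically by Biferale, Crisanti, Vergassola and Vulpiani \cite{BCVV}, and in many later computations such as \cite{WXZ}.

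The closest rigorous work is that of Cooperman, Iyer and Nolen \cite{CIN}. They study a discrete-time model in which an expanding Bernoulli map alternates with a small Gaussian step, and prove that its asymptotic variance stays bounded above and away from zero. Expanding maps are not invertible, so they are not generated by a velocity field. To the best of our knowledge, residual diffusivity has not been established before for a chaotic periodic velocity field that is smooth, or even Lipschitz.

There are three related lines of work. First, the spectra of Anosov maps and flows are stable under small noise \cite{BKL,DZ}. This does not apply to \eqref{SDE}, because $\T^3$ carries no Anosov flow \cite{PT} and no Anosov diffeomorphism of $\T^2$ is isotopic to the identity. Second, mixing accelerates dissipation \cite{CDE,FI}, and the optimal rate is known for a time-periodic Lipschitz flow \cite{ELM}. A bound on the dissipation time controls $\Deff^\kappa$ only from above, and by a quantity which diverges as $\kappa\to0$. Third, anomalous diffusion is known for H\"older continuous fields with infinitely many active scales \cite{AV}. There it is caused by the roughness of the field.

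We borrow several ideas from earlier work. Proposition \ref{PH2} is a weighted form of an estimate used in \cite{CDE}. Measuring regularity along stable leaves only is the principle behind the anisotropic spaces of \cite{BKL}. Our steady flow is made smooth by the flattening device of Katok \cite{Kat}, and the figure-eight knot complement was used as a steady mixer by MacKay \cite{Mac}. The topological argument in the planar case is due to Llibre and MacKay \cite{LM}.

\subsection{Notation}
We treat both settings on $\T^3=\R^3/\Z^3$, and let $\n$ be the number of space variables. In the steady case $\n=3$ and $b:=u$. In the planar case $\n=2$, the variable $x_3$ is time, and $b:=(u,1)$. We identify $\R^2$ with $\R^2\times\{0\}$. The operators $\nabla$, $\nabla^2$ and $\Delta$ act on the first $\n$ variables, and $D$ acts on all three. The generator of \eqref{SDE} is then
$$\mathcal{L}^\kappa\,=\,b\cdot D+\kappa\Delta\,,$$
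and $\{\mathcal{P}^\kappa_t\}_{t\ge0}$ is its semigroup. We write $\|\cdot\|_p$ for the $L^p$ norm of a function on its domain, and $|A|$ for the area of a planar set $A$.

Throughout, $\kappa\in(0,1/2]$, and the positive constants $C$ and $c$ depend on the flow only. We write
$$A\preceq A'\qquad\text{if for every $\epsilon>0$ there is $C_\epsilon$ such that}\quad A\le C_\epsilon\kappa^{-\epsilon}A'\,,$$
where $C_\epsilon$ depends only on $\epsilon$ and the flow. For example, $|\log\kappa|\preceq1$.

\subsection{Organization of the article}
Section \ref{S2} introduces the assumptions, the corrector and the matrix $\Deff^0$. Section \ref{S3} proves \eqref{main} under these assumptions. Section \ref{S4} constructs the two flows and gives the consequences for advection--diffusion equations.

\section{Structural properties of the flow and of the corrector}\label{S2}

Our first assumption allows $b$ to vanish, but only to infinite order.

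\medskip
\begin{description}
\item[(A1)]
\begin{enumerate}
\item[(i)] $u$ is Lipschitz on $\T^3$ and $\nabla\cdot u=0$. Its mean over the first $\n$ variables is a constant $\bar u$, and $\bar u=0$ if $\n=3$.
\item[(ii)] $b=\psi V$, where $V$ is bounded, $\psi\ge0$ is Lipschitz and positive a.e., and $\psi\equiv1$ if $\n=2$. For every $\epsilon\in(0,1)$,
$$|D\psi|+|Db|\,\le\,C_\epsilon\,\psi^{1-\epsilon}\qquad\text{a.e.}$$
\end{enumerate}
\end{description}
\medskip

Fix a unit vector $e\in\R^\n$, and put
$$f:=e\cdot(u-\bar u)\,,\qquad \beta:=\int_0^\infty\mathcal{P}_t^\kappa f\,\D t\,.$$
The corrector $\beta$ is periodic, has mean zero in the first $\n$ variables, and solves $\mathcal{L}^\kappa\beta=-f$. By elliptic or parabolic regularity, $D\beta$ and $\nabla^2\beta$ are continuous and $D\nabla\beta\in L^2$. The classical formula for the effective diffusivity \cite{BLP,MK} is
\begin{equation}\label{Dkappa}
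e\cdot\Deff^\kappa e\,=\,\kappa\|e+\nabla\beta\|_2^2\,=\,\kappa+\cE\,,\qquad \cE:=\kappa\|\nabla\beta\|_2^2=\int_{\T^3}f\beta\,\D x\,.
\end{equation}

Poincar\'e's inequality gives $\kappa\|\beta\|_2^2\le C\cE$, and hence $\|\beta\|_2\le C/\kappa$. In the variables $x/\kappa$, the equation for $\beta$ has unit diffusivity, bounded drift and bounded right-hand side. Interior estimates therefore give the crude bound
\begin{equation}\label{crude}
\|\beta\|_\infty+\|\nabla\beta\|_\infty\,\le\,C\kappa^{-4}\,.
\end{equation}

\begin{proposition}\label{PH2}
Under \textup{(A1)},
$$\cH^2:=\int_{\T^3}\frac{\kappa^2|\Delta\beta|^2}{\psi+\kappa}\,\D x\,\preceq\,1+\cE\,,\qquad\text{and}\qquad\kappa\|\nabla^2\beta\|_2\le C\cH\,.$$
\end{proposition}

\begin{proof}
Let $w:=1/(\psi+\kappa)$. Since $\psi^{1-\epsilon}\le\kappa^{-\epsilon}(\psi+\kappa)$, we have
$$w|Db|\preceq1\,,\qquad|Dw|\preceq w\,,\qquad|b\cdot Dw|\preceq1\,.$$
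Multiply $\kappa\Delta\beta=-f-b\cdot D\beta$ by $\nabla\cdot(w\nabla\beta)$ and integrate by parts. As $b$ is divergence-free,
\begin{align*}
\kappa\int w|\Delta\beta|^2\,=\,&-\kappa\int\Delta\beta\,\nabla w\cdot\nabla\beta+\int w\,\nabla f\cdot\nabla\beta\\
&+\sum_{i,j\le\n}\int w\,\partial_iu_j\,\partial_i\beta\,\partial_j\beta-\frac12\int(b\cdot Dw)|\nabla\beta|^2\,.
\end{align*}
The last three terms are $\preceq1+\|\nabla\beta\|_2^2$ in absolute value. The first is at most
$$\frac\kappa2\int w|\Delta\beta|^2+\frac\kappa2\int\frac{|\nabla w|^2}{w}|\nabla\beta|^2\,,$$
and $\kappa|\nabla w|^2/w\preceq\kappa w\le1$. Absorbing the first integral and multiplying by $\kappa$ proves the first claim. The second holds because $\|\nabla^2\beta\|_2=\|\Delta\beta\|_2$ and $\psi$ is bounded.
\end{proof}

We next describe the chaotic structure of the flow.

\begin{definition}\label{Dbaker}
Let $\Sigma$ be a finite disjoint union of open rectangles, with coordinates $\zeta=(\xi,\eta)$ parallel to their sides. Suppose that each rectangle is cut by vertical segments into finitely many open \emph{strips} of full height. A map $F$, defined on the strips, is a \emph{baker map} with stretch factor $\lambda>1$ if the following hold.
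\begin{enumerate}
\item[(i)] On each strip, $F$ is affine with linear part $\mathrm{diag}(\pm\lambda,\pm\lambda^{-1})$, and the image is a subrectangle of full width of one of the rectangles.
\item[(ii)] These images are disjoint and cover $\Sigma$ up to a null set.
\item[(iii)] The transition matrix between the strips is irreducible and aperiodic.
\end{enumerate}
\end{definition}

A baker map is invertible a.e.\ and preserves area. Let $\sigma_j(\zeta)$, $j\in\Z$, be the strip containing $F^j\zeta$. Under normalized area, $\{\sigma_j\}_{j\in\Z}$ is a stationary, irreducible and aperiodic finite Markov chain. Hence there is $q\in(0,1)$ such that
\begin{equation}\label{mix}
\Bigl|\int_\Sigma g_1g_2\,\D\zeta\Bigr|\,\le\,Cq^N\|g_1\|_2\|g_2\|_2
\end{equation}
whenever $\int g_1=0$, $g_1$ is a function of $\{\sigma_j\}_{j\le i}$, and $g_2$ is a function of $\{\sigma_j\}_{j\ge i+N}$. For $i,j\ge0$, the sets on which $(\sigma_{-i},\dots,\sigma_j)$ is constant are rectangles of width comparable to $\lambda^{-j}$ and height comparable to $\lambda^{-i}$.

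We assume that the flow of $V$ is the suspension of a baker map, in coordinates which degenerate at most polynomially. Put $Q:=\Sigma\times[0,2]$. For $\delta\in(0,1)$, let $\Sigma_\delta$ be the set of points at distance more than $\delta$ from the boundary of their strip. Then $|\Sigma\setminus\Sigma_\delta|\le C\delta$.

\medskip
\begin{description}
\item[(A2)] There are a baker map $F$ on $\Sigma$, a bounded smooth map $\Phi\colon Q\to\R^3$, and a $\Z^3$-valued function $k$ which is constant on each strip, such that
\begin{enumerate}
\item[(i)] $\partial_s\Phi=V(\Phi)$, and $\Phi(\zeta,s+1)=\Phi(F\zeta,s)+k(\zeta)$ for $s\in[0,1]$;
\item[(ii)] modulo $\Z^3$, $\Phi$ is a diffeomorphism of $\Sigma\times(0,1)$ onto an open subset of $\T^3$ of full measure, and $\psi(\Phi)\,|\det D\Phi|=1$ on $Q$;
\item[(iii)] if $\n=2$, then $\Phi_3(\zeta,s)=s$.
\end{enumerate}
\medskip
\item[(A3)]
\begin{enumerate}
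\item[(i)] There is $m\ge1$ such that, on $\Sigma_\delta\times[0,2]$, the function $1/\psi(\Phi)$ and the derivatives of $\Phi$ of order at most three are bounded by $C\delta^{-m}$.
\item[(ii)] $\psi(\Phi(\zeta,s))\le C\psi(\Phi(\zeta,s'))$ for all $\zeta\in\Sigma$ and $s,s'\in[0,2]$.
\end{enumerate}
\end{description}
\medskip

By (A2), for every periodic $g$ such that $g\psi$ is integrable,
\begin{equation}\label{change}
\int_{\Sigma\times(0,1)}g(\Phi)\,=\,\int_{\Sigma\times(1,2)}g(\Phi)\,=\,\int_{\T^3}g\,\psi\,\D x\,.
\end{equation}
Define the centred position and the centred jump by
$$P(\zeta,s):=e\cdot\bigl(\Phi(\zeta,s)-s\bar u\bigr)\,,\qquad y(\zeta):=e\cdot\bigl(k(\zeta)-\bar u\bigr)\,.$$
The function $P$ is bounded. Since either $\bar u=0$ or $\psi\equiv1$, we have
\begin{equation}\label{Peq}
\partial_sP=(f/\psi)(\Phi)\,,\qquad P(\zeta,s+1)=P(F\zeta,s)+y(\zeta)\,.
\end{equation}
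In particular, $\int_\Sigma y=\int_{\T^3}f=0$. In view of \eqref{mix}, we may define a symmetric matrix $\Deff^0$ by
\begin{equation}\label{D0}
e\cdot\Deff^0e\,:=\,\frac12\int_\Sigma y^2\,\D\zeta+\sum_{j=1}^\infty\int_\Sigma y\;(y\circ F^j)\,\D\zeta\,.
\end{equation}

\begin{proposition}\label{Pdet}
Assume \textup{(A1)} and \textup{(A2)}, and let $\phi_t$ be the flow of $b$ on $\R^3$.
\begin{enumerate}
\item[(i)] The induced flow on $\T^3$ is ergodic and has positive entropy with respect to Lebesgue measure.
\item[(ii)] If $x$ is uniformly distributed in $[0,1]^3$, then the first $\n$ components of $\varepsilon\phi_{t/\varepsilon^2}(x)-\bar ut/\varepsilon$ converge in law to a Brownian motion with covariance $2\Deff^0$.
\item[(iii)] If $e\cdot\Deff^0e=0$, then $e\cdot(\phi_t(x)-x-t\bar u)$ is bounded uniformly in $x\in\R^3$ and $t\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The flow on $\T^3$ is isomorphic to the special flow over $F$ with roof $\int_0^1\psi(\Phi(\zeta,s))^{-1}\D s$. By \eqref{change}, the integral of the roof over $\Sigma$ equals $1$. Since $F$ is ergodic with entropy $\log\lambda$, (i) follows from Abramov's formula.

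For a.e.\ $x$ we have $x=\Phi(\zeta,s)$ modulo $\Z^3$, with $s\in(0,1)$. Let $N_t$ be the number of returns of its orbit to the base up to time $t$. Then
\begin{equation}\label{walk}
e\cdot\bigl(\phi_t(x)-x-t\bar u\bigr)\,=\,\sum_{0\le j<N_t}y(F^j\zeta)+O(1)\,,
\end{equation}
uniformly in $x$ and $t$, and $N_t/t\to|\Sigma|$ a.e.\ by Birkhoff's theorem. Under normalized area, the sums of the first $\n$ components of $k-\bar u$ satisfy the functional CLT for finite Markov chains, with covariance $2\Deff^0/|\Sigma|$. The same limit holds under every absolutely continuous initial law \cite{Zwe}. A random change of time gives (ii).

Finally, solving the Poisson equation of the chain, we write $\sum_{j<N}y\circ F^j$ as a bounded term plus a martingale. The increments of this martingale are stationary, with variance $2e\cdot\Deff^0e/|\Sigma|$. If the variance is zero, the left-hand side of \eqref{walk} is uniformly bounded for a.e.\ $x$, and by continuity for all $x$.
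\end{proof}

\section{The limit of the effective diffusivity}\label{S3}

In this section we assume (A1)--(A3). We study the function
$$B\,:=\,P+\beta(\Phi)\qquad\text{on }Q\,.$$
Let $\cM$ be the operator $\psi^{-1}\Delta$ written in the coordinates $(\xi,\eta,s)$, so that locally $\cM(g\circ\Phi)=(\psi^{-1}\Delta g)\circ\Phi$. The equation for $\beta$ and \eqref{Peq} give
\begin{equation}\label{Beq}
\partial_sB+\kappa\cM B=0\,,\qquad B(\zeta,s+1)=B(F\zeta,s)+y(\zeta)\,.
\end{equation}

The operator $\cM$ has a non-negative principal part and no term of order zero. By (A2)(ii), it is symmetric with respect to $\D\zeta\,\D s$. By (A2)(iii), it differentiates only in the first $\n$ of the variables $(\xi,\eta,s)$. By (A3)(i), and since $|\det D\Phi|\ge c$, the following bounds hold on $\Sigma_\delta\times[0,2]$:
\begin{itemize}
\item the coefficients of $\cM$ and their first derivatives are at most $C\delta^{-C}$;
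\item the derivatives of $B$ of order one and two in those $\n$ variables are at most $C\delta^{-C}(1+|\nabla\beta|+|\nabla^2\beta|)(\Phi)$.
\end{itemize}
Below, $M\ge1$ is a fixed exponent, larger than the finitely many exponents of $1/\delta$ produced by these bounds and by cut-off functions. From \eqref{crude} we also have
\begin{equation}\label{crudeB}
|B|\le C\kappa^{-4}\ \text{ on }Q\,,\qquad|\partial_\xi B|+|\partial_\eta B|\le C\kappa^{-4}\delta^{-m}\ \text{ on }\Sigma_\delta\times[0,2]\,.
\end{equation}

Put $Z:=\kappa\cM B=\kappa(\psi^{-1}\Delta\beta)(\Phi)$. By \eqref{change} and the Cauchy--Schwarz inequality with weight $\psi+\kappa$, every measurable $A\subseteq\Sigma$ satisfies
\begin{equation}\label{Zsmall}
\int_{A\times[0,2]}|Z|\,\le\,C\cH\,\bigl(|A|+\kappa\bigr)^{1/2}\,.
\end{equation}

Fix a smooth probability density $\chi$ with compact support in $(0,1)$. Let $\Theta$ be the primitive of $\chi(s)-\chi(s-1)$ which vanishes at $0$. Then $0\le\Theta\le1$, the support of $\Theta$ is compact in $(0,2)$, and $\Theta(s)+\Theta(s+1)=1$ on $[0,1]$. Set
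$$v(\zeta):=\int_0^1\chi(s)B(\zeta,s)\,\D s\,,\qquad R(\zeta):=\int_0^2\Theta(s)Z(\zeta,s)\,\D s\,,$$
and let $\bar v$ be the average of $v$ over $\Sigma$. The following lemma transfers the corrector equation and the pairing in \eqref{Dkappa} to $\Sigma$.

\begin{lemma}\label{Lid}
We have
\begin{align}
v&\,=\,y+v\circ F+R\,,\label{cohom}\\
\cE&\,=\,\frac12\int_\Sigma y^2+\int_\Sigma y\,(v\circ F)+\int_Q\Theta PZ\,.\label{energy}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{Beq},
$$R=-\int_0^2\Theta\,\partial_sB\,\D s=\int_0^2\Theta'B\,\D s=v-(v\circ F+y)\,.$$
Next, let $J:=PB-P^2/2$, so that $\partial_sJ=(B-P)\partial_sP-PZ$. We use \eqref{change}, \eqref{Peq}, the invariance of area under $F$, and the identity $\Theta(s)+\Theta(s+1)=1$. They give
$$\cE=\int_Q\Theta\,(B-P)\,\partial_sP=\int_\Sigma\int_0^1\chi(s)\bigl(J(\zeta,s+1)-J(\zeta,s)\bigr)\,\D s\,\D\zeta+\int_Q\Theta PZ\,.$$
Moreover, $J(\zeta,s+1)=J(F\zeta,s)+y(\zeta)B(F\zeta,s)+y(\zeta)^2/2$. The two terms containing $J$ cancel after integration over $\Sigma$, which leaves \eqref{energy}.
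\end{proof}

\subsection{The size of the corrector}

\begin{proposition}\label{Psize}
Under \textup{(A1)--(A3)}, we have $\cE+\cH+\|B-\bar v\|_2+\|v-\bar v\|_2\preceq1$.
\end{proposition}

\begin{proof}
We first estimate the variation of $B$ along the flow. Let $A$ be the set of $\zeta$ such that $\psi(\Phi(\zeta,s))<\kappa$ for some $s\in[0,2]$. By (A3)(ii), $\psi(\Phi)\le C\kappa$ on $A\times[0,2]$. Hence, by \eqref{change},
$$\int_{A\times[0,2]}|B-v|^2\,\le\,C\int_{A\times[0,2]}B^2\,\le\,C\kappa\int_{\T^3}(1+\beta^2)\,\le\,C(1+\cE)\,.$$
Outside $A$ we use $\partial_sB=-Z$, and obtain
$$\int_{(\Sigma\setminus A)\times[0,2]}|B-v|^2\,\le\,C\int_{(\Sigma\setminus A)\times[0,2]}Z^2\,\le\,C\int_{\{\psi\ge\kappa\}}\frac{\kappa^2|\Delta\beta|^2}{\psi}\,\le\,C\cH^2\,.$$
Since $v\circ F+y-v=\int_0^1\chi(s)(B(\cdot,s+1)-v)\,\D s$, Proposition \ref{PH2} yields
\begin{equation}\label{almostinv}
\|B-v\|_2+\|v\circ F-v\|_2\,\preceq\,(1+\cE)^{1/2}\,.
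\end{equation}

We now use mixing. Let $v_N$ be the conditional expectation of $v-\bar v$ given $(\sigma_{-N},\dots,\sigma_N)$. For large $N$, \eqref{mix} gives $|\int v_N\,(v_N\circ F^{3N})|\le\|v_N\|_2^2/2$. Thus $\|v_N\|_2\le\|v_N\circ F^{3N}-v_N\|_2$, and therefore
$$\|v-\bar v\|_2\,\le\,3N\|v\circ F-v\|_2+3\|v-\bar v-v_N\|_2\,.$$
The conditioning rectangles have diameter at most $C\lambda^{-N}$. If $\delta\ge\lambda^{-N}$, those which are not contained in $\Sigma_\delta$ have total area at most $C\delta$. So \eqref{crudeB} implies
$$\|v-\bar v-v_N\|_2\,\le\,C\kappa^{-4}\bigl(\delta^{1/2}+\lambda^{-N}\delta^{-m}\bigr)\,.$$
This is bounded if $\delta=\kappa^8$ and $N$ is the integer part of a sufficiently large multiple of $|\log\kappa|$. By \eqref{almostinv}, we conclude that $\|v-\bar v\|_2\preceq(1+\cE)^{1/2}$.

Finally, since $\int y=0$, relations \eqref{energy} and \eqref{Zsmall} give
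$$\cE\,\le\,C\bigl(1+\|v-\bar v\|_2+\cH\bigr)\,\preceq\,(1+\cE)^{1/2}\,.$$
Hence $\cE\preceq1$, and the other bounds follow.
\end{proof}

The function $Z$ need not be small in norm. It is, however, small when tested against functions which do not oscillate too rapidly. Put $\gamma:=1/(4M)$.

\begin{lemma}\label{Lweak}
Uniformly in $j\ge1$,
$$\Bigl|\int_Q\Theta PZ\Bigr|\,\preceq\,\kappa^\gamma\,,\qquad\Bigl|\int_\Sigma(y\circ F^{-j})\,R\Bigr|\,\preceq\,\lambda^{j/2}\kappa^\gamma\,.$$
\end{lemma}

\begin{proof}
Both integrals have the form $\int_Q\Theta gZ$, where $g=y\circ F^{-j}$, or $g=P$ and $j=0$. There are at most $C\lambda^j$ rectangles on which $(\sigma_{-j},\dots,\sigma_0)$ is constant. Let $a\colon\Sigma\to[0,1]$ be smooth, equal to $0$ within distance $\delta$ of their boundaries and to $1$ beyond distance $2\delta$, with derivatives of order $i\le2$ bounded by $C\delta^{-i}$. Then $|\{a\ne1\}|\le C\lambda^j\delta$. By \eqref{Zsmall} and Proposition \ref{Psize},
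$$\Bigl|\int_Q(1-a)\Theta gZ\Bigr|\,\preceq\,(\lambda^j\delta+\kappa)^{1/2}\,.$$
The function $a\Theta g$ is smooth and compactly supported. The symmetry of $\cM$ gives
$$\Bigl|\int_Qa\Theta gZ\Bigr|\,=\,\kappa\Bigl|\int_Q(B-\bar v)\,\cM(a\Theta g)\Bigr|\,\preceq\,\kappa\delta^{-M}\,.$$
The choice $\delta=\kappa^{1/(2M)}$ proves both claims.
\end{proof}

\subsection{Regularity in the contracting direction}
For $h>0$ write $\zeta_h:=(\xi,\eta+h)$, and define
$$\omega(h)\,:=\,\int\int_0^1\chi(s)\,\bigl|B(\zeta_h,s)-B(\zeta,s)\bigr|\,\D s\,\D\zeta\,.$$
The outer integral is taken over those $\zeta$ for which $\zeta$ and $\zeta_h$ lie in the same strip.

\begin{proposition}\label{Pstable}
Under \textup{(A1)--(A3)}, we have $\omega(h)\preceq(h+\kappa)^\gamma$, uniformly in $h>0$.
\end{proposition}

\begin{proof}
By Proposition \ref{Psize}, $\omega(h)\preceq1$, so we may assume $h<1/2$. We claim that, for $0<h\le\delta<1$,
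\begin{equation}\label{onestep}
\omega(h)-\omega(h/\lambda)\,\preceq\,\delta^{1/2}+(h+\kappa)\delta^{-M}\,.
\end{equation}

Let $G(\zeta,s):=B(\zeta_h,s)-B(\zeta,s)$. Subtracting \eqref{Beq} at the two points, we obtain
$$\partial_sG+\kappa\cM G=Y\qquad\text{on }\Sigma_{2\delta}\times(0,2)\,,$$
where $Y$ comes from the difference between the coefficients of $\cM$ at $\zeta$ and at $\zeta_h$. The segment joining these points lies in $\Sigma_\delta$. Hence
$$|Y(\zeta,s)|\,\le\,C\kappa h\,\delta^{-M}\bigl(1+|\nabla\beta|+|\nabla^2\beta|\bigr)\bigl(\Phi(\zeta_h,s)\bigr)\,.$$
Propositions \ref{PH2} and \ref{Psize} show that $\|Y\|_1\preceq h\delta^{-M}$.

Let $a\colon\Sigma\to[0,1]$ be smooth, supported in $\Sigma_{2\delta}$ and equal to $1$ on $\Sigma_{3\delta}$, with derivatives of order $i\le2$ bounded by $C\delta^{-i}$. By convexity, $(\partial_s+\kappa\cM)\sqrt{G^2+\nu}\ge-|Y|$ for every $\nu>0$. We multiply by $a\Theta$, integrate by parts, and let $\nu\to0$. This gives
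\begin{equation}\label{kato}
\int_Qa\,\Theta'\,|G|\,\le\,\kappa\int_Q|G|\,|\cM(a\Theta)|+\|Y\|_1\,\preceq\,(\kappa+h)\delta^{-M}\,.
\end{equation}
The left-hand side equals $I_0-I_1$, where
$$I_i:=\int_\Sigma\int_0^1a(\zeta)\chi(s)\,|G(\zeta,s+i)|\,\D s\,\D\zeta\,.$$
By the Cauchy--Schwarz inequality,
$$\omega(h)-I_0\,\le\,C\delta^{1/2}\|B-\bar v\|_2\,\preceq\,\delta^{1/2}\,.$$
Since $y$ is constant on strips, $G(\zeta,s+1)=B(F\zeta_h,s)-B(F\zeta,s)$. The points $F\zeta$ and $F\zeta_h$ are the ends of a vertical segment of length $h/\lambda$. As $F$ is injective and preserves area, $I_1\le\omega(h/\lambda)$. Together with \eqref{kato}, this proves \eqref{onestep}.

Now fix $\delta=(h+\kappa)^{1/(2M)}$, and apply \eqref{onestep} to $h,h/\lambda,\dots,h/\lambda^{N-1}$. We get
$$\omega(h)-\omega(h/\lambda^N)\,\preceq\,N(h+\kappa)^\gamma\,.$$
Choose $N\le C|\log\kappa|$ with $\lambda^{-N}\le\kappa^{5m+5}$. Then \eqref{crudeB}, with $\kappa^5$ in place of $\delta$, gives $\omega(h/\lambda^N)\le C\kappa$. The assertion follows.
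\end{proof}

\subsection{Identification of the limit}
The preceding estimates determine the limit of $\Deff^\kappa$.

\begin{theorem}\label{Tmain}
Under \textup{(A1)--(A3)}, there are $C,c>0$ such that $|\Deff^\kappa-\Deff^0|\le C\kappa^c$ for all $\kappa\in(0,1/2]$.
\end{theorem}

\begin{proof}
Iterating \eqref{cohom}, we have for every $N\ge1$
$$v\circ F\,=\,\sum_{j=1}^{2N-1}(y+R)\circ F^j+v\circ F^{2N}\,.$$
We insert this into \eqref{energy} and compare the result with \eqref{D0}. By \eqref{mix} and Lemma \ref{Lweak},
\begin{equation}\label{almost}
|\cE-e\cdot\Deff^0e|\,\preceq\,q^N+\lambda^N\kappa^\gamma+\Bigl|\int_\Sigma(y\circ F^{-2N})\,v\Bigr|\,.
\end{equation}

Let $\tilde v$ be the conditional expectation of $v$ given $\{\sigma_j\}_{j\ge-N}$. It is obtained by averaging $v$ over vertical segments whose lengths are comparable to $\lambda^{-N}$. Proposition \ref{Pstable} therefore gives
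$$\|v-\tilde v\|_1\,\le\,C\lambda^N\int_0^{C\lambda^{-N}}\omega(h)\,\D h\,\preceq\,(\lambda^{-N}+\kappa)^\gamma\,.$$
On the other hand, $y\circ F^{-2N}$ is a bounded function of $\sigma_{-2N}$ with mean zero. By \eqref{mix} and Proposition \ref{Psize},
$$\Bigl|\int_\Sigma(y\circ F^{-2N})\,\tilde v\Bigr|\,\le\,Cq^N\|\tilde v-\bar v\|_2\,\preceq\,q^N\,.$$
Thus the right-hand side of \eqref{almost} is $\preceq q^N+\lambda^N\kappa^\gamma+\lambda^{-\gamma N}$.

Let $N$ be the least integer with $\lambda^N\ge\kappa^{-\gamma/2}$. Each of the three terms is then at most a constant times a positive power of $\kappa$. By \eqref{Dkappa}, $|e\cdot(\Deff^\kappa-\Deff^0)e|\le C\kappa^c$. The theorem follows by polarization.
\end{proof}

\section{Flows with residual diffusivity, and homogenization}\label{S4}

Both flows are built from pseudo-Anosov maps. Consider a closed, connected, oriented surface which is flat outside a finite set of marked points, with cone angles in $\pi\mathbb{N}$ at those points and flat transition maps of the form $\zeta\mapsto\pm\zeta+\mathrm{const}$. By a \emph{pseudo-Anosov map} we mean a homeomorphism which permutes the marked points and has derivative $\pm\,\mathrm{diag}(\lambda,\lambda^{-1})$, $\lambda>1$, in the flat charts.

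We use the following standard fact \cite{FLP,BH}. Such a map has a Markov partition whose open rectangles are embedded and contain no marked point, and whose transition matrix is irreducible and aperiodic. Its restriction to these rectangles is thus a baker map. Note that the points of $\Sigma_\delta$ are at flat distance at least $\delta$ from the marked points.

\subsection{The steady three-dimensional case}
Let $\Gamma$ be the crystallographic group $P2_13$. It is generated by the translations of $\Z^3$ and by the maps
$$(x_1,x_2,x_3)\mapsto(x_3,x_1,x_2)\,,\qquad(x_1,x_2,x_3)\mapsto\bigl(\tfrac12-x_1,\,-x_2,\,\tfrac12+x_3\bigr)\,.$$
Its non-trivial elements with fixed points are rotations of order three. Their axes are disjoint, and project to a finite union $\cK\subset\T^3$ of closed geodesics. We need two classical facts.
\begin{itemize}
\item The quotient $\R^3/\Gamma$ is the three-sphere, and the image of the axes is the figure-eight knot \cite{Dun}.
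\item The exterior of the figure-eight knot is diffeomorphic to the mapping torus of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)\colon\T^2\to\T^2$ with a tubular neighbourhood of the orbit of $0$ removed \cite{BZ}.
\end{itemize}

\begin{theorem}\label{T3D}
There is a divergence-free field $u\in C^\infty(\T^3,\R^3)$ of mean zero with the following properties. It vanishes only on $\cK$, and its flow is ergodic and has positive entropy. Its effective diffusivity is a scalar matrix $d(\kappa)\mathbb{I}_3$, and there are $d_0,C,c>0$ such that
$$|d(\kappa)-d_0|\,\le\,C\kappa^c\qquad\forall\,\kappa\in(0,1/2]\,.$$
Moreover, $2d_0\mathbb{I}_3$ is the covariance in the CLT for the flow of $u$.
\end{theorem}

\begin{proof}
\emph{Step 1: construction.} Let $\mathcal N$ be the above mapping torus with the orbit of $0$ removed. It carries the suspension field $V_0$ and the invariant volume $\D\xi\,\D\eta\,\D t$. Here $(\xi,\eta)$ are orthonormal coordinates along the eigendirections, with eigenvalues $\mu>1$ and $\mu^{-1}$.

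Near the removed orbit, $(\mu^t\xi,\mu^{-t}\eta)$ and $t\in\R/\Z$ are well-defined coordinates. Writing the first pair in polar form $(r,\vartheta)$, we have
\begin{equation}\label{V0}
V_0=\partial_t+(\log\mu)\bigl(\cos2\vartheta\;r\partial_r-\sin2\vartheta\;\partial_\vartheta\bigr)\,,\qquad\D\xi\,\D\eta\,\D t=r\,\D r\,\D\vartheta\,\D t\,.
\end{equation}
Near each component of $\cK$ we use cylindrical coordinates $(\rho,\alpha)$, where $\rho$ is the distance to $\cK$ and $\alpha$ ranges over a two-torus.

By the two facts above, for small $\rho_0$ there is a diffeomorphism from $\{\rho\ge\rho_0\}/\Gamma$ onto $\mathcal N\setminus\{r<\mathrm{e}^{-1/\rho_0}\}$. By the uniqueness of collars, we may take it to be a product map near the boundary, with $r=\mathrm{e}^{-1/\rho}$. We extend it by the same formula to $0<\rho<\rho_0$. The result is a smooth, finite, $\Gamma$-invariant covering $\Pi\colon\T^3\setminus\cK\to\mathcal N$. Near each component of $\cK$ it has the form
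\begin{equation}\label{flat}
r=\mathrm{e}^{-1/\rho}\,,\qquad(\vartheta,t)=\Pi_0(\alpha)\,,
\end{equation}
where $\Pi_0$ is a smooth covering of tori.

Let $\ell$ be the number of components of $\Pi^{-1}(\{t=0\})$. Define
$$V:=\ell\,\Pi^*V_0\,,\qquad\psi:=\ell^{-1}|\det D\Pi|\,,\qquad u:=\psi V$$
outside $\cK$, and let all three vanish on $\cK$. The determinant is taken with respect to Lebesgue measure and the invariant volume of $\mathcal N$.

\medskip
\emph{Step 2: assumption \textup{(A1)}.} Under \eqref{flat} we have $r\partial_r=\rho^2\partial_\rho$. By \eqref{V0}, near $\cK$,
\begin{equation}\label{local}
\psi=\mathrm{e}^{-2/\rho}\rho^{-3}\,a_1(\alpha)\,,\qquad V=a_2(\alpha)\,\rho^2\partial_\rho+V_1(\alpha)\,.
\end{equation}
Here $a_1>0$ and $a_2$ are smooth functions, and $V_1$ is a smooth vector field, on the two-torus. So $V$ is bounded, and every Cartesian derivative of $\psi$ and $u$ is $O(\mathrm{e}^{-2/\rho}\rho^{-C})$, with $C$ depending on the order. Hence $\psi$ and $u$ are smooth on $\T^3$, and (A1)(ii) holds.

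Since $V$ preserves $\psi\,\D x$, the field $u$ is divergence-free. It is also $\Gamma$-invariant. The linear parts of $\Gamma$ have no common non-zero fixed vector, so $\bar u=0$.

\medskip
\emph{Step 3: assumptions \textup{(A2)} and \textup{(A3)}.} Since $\T^3\setminus\cK$ is connected, the time-one map of $\Pi^*V_0$ permutes the $\ell$ components of $\Pi^{-1}(\{t=0\})$ cyclically. Let $S$ be one of them. It is a global section for $V$ with return time $1$. It is also a connected finite cover of the punctured flat torus, and the return map has derivative $\mathrm{diag}(\mu^\ell,\mu^{-\ell})$. After the punctures are filled in, the return map is pseudo-Anosov. Let $F$ be the corresponding baker map.

Lift each open rectangle to $\R^3$, and let $\Phi(\zeta,s)$ be the image of the lift of $\zeta$ under the time-$s$ map of $V$. The lifts are bounded, because $\vartheta$ varies by a bounded amount in each of the finitely many sectors in which a rectangle approaches a puncture. As $V$ is bounded, so is $\Phi$. The vector $k(\zeta)=\Phi(\zeta,1)-\Phi(F\zeta,0)$ belongs to $\Z^3$ and is continuous on each strip, hence constant there. Finally, $t=\ell s$ gives $\psi\,\D x=\D\zeta\,\D s$. This proves (A2).

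By \eqref{V0}, $r$ changes by a bounded factor along an orbit of $V$ in time $2$. By \eqref{local}, $\psi$ is comparable to $r^2|\log r|^3$ near $\cK$, and elsewhere it is bounded above and away from zero. This proves (A3)(ii).

If $\zeta\in\Sigma_\delta$, then $r\ge c\delta$ whenever its orbit is near $\cK$ and $s\in[0,2]$. So $\psi(\Phi)\ge c\delta^2$. The derivatives of order $i$ of $\vartheta$, $t$ and $\rho=1/|\log r|$ with respect to $(\zeta,s)$ are $O(r^{-i})$. The Cartesian coordinates are locally smooth functions of $(\rho,\vartheta,t)$, with uniformly bounded derivatives. This proves (A3)(i).

\medskip
\emph{Step 4: the limit.} The elements of $\Gamma$ map solutions of \eqref{SDE} to solutions. Thus $\Deff^\kappa$ commutes with $\mathrm{diag}(-1,-1,1)$ and with the cyclic permutation of coordinates, and so it is scalar. By Theorem \ref{Tmain}, $\Deff^0=d_0\mathbb{I}_3$ with $d_0\ge0$. In view of that theorem and Proposition \ref{Pdet}, it remains to show that $d_0>0$.

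Suppose that $d_0=0$. By Proposition \ref{Pdet}(iii), the forward orbits of $u$ in $\R^3$ then have uniformly bounded diameter. For any integer $L\ge1$, the complement of the axes in $\R^3/L\Z^3$ is a connected finite cover of $\mathcal N$. As in Step 3, the flow of $V$ on it is the suspension of a pseudo-Anosov map. It is therefore ergodic and has a dense forward orbit, which is also a forward orbit of $u$. For large $L$ this is a contradiction.
\end{proof}

\subsection{The time-periodic planar case}

\begin{theorem}\label{T2D}
There is a Lipschitz, divergence-free field $u\colon\T^2\times\T\to\R^2$, smooth outside finitely many closed curves in space-time, with the following properties. Its period map is isomorphic to a mixing Markov shift of positive entropy. The estimate \eqref{main} holds with a positive definite matrix $\Deff^0$, and $2\Deff^0$ is the covariance in the CLT for the flow of $u$.
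\end{theorem}

\begin{proof}
\emph{Step 1: the period map.} We follow \cite{LM}. Choose three points of $\T^2$. Push the second once around a horizontal loop and then the third once around a vertical loop, each time avoiding the other two points. This gives a homeomorphism which is isotopic to the identity and fixes the three points. One of its lifts displaces them by $(0,0)$, $(1,0)$ and $(0,1)$.

By Thurston's classification \cite{FLP,FM}, its isotopy class relative to the three points is periodic, reducible or pseudo-Anosov. In the first two cases, some positive power is isotopic, relative to the points, to a map which fixes a simple closed curve pointwise. The curve either bounds a disc containing at least two of the points, or is non-contractible. In the first situation the two points have the same displacement. In the second, the differences of the three displacements are parallel to the homology class of the curve. Both are impossible.

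We thus obtain a pseudo-Anosov map $T$ of the torus. It is homotopic to the identity, and it has three fixed points with non-collinear displacements. Passing to a power, we may assume that $T$ fixes every marked point and every separatrix. We normalize the flat area to be $1$.

\medskip
\emph{Step 2: the velocity field.} At a marked point with cone angle $p\pi$, let $(r,\vartheta)$ be flat polar coordinates, with $\vartheta\in\R/p\pi\Z$ measured from an expanding separatrix. We use $\sqrt{p/2}\;r\,\mathrm{e}^{2\mathrm{i}\vartheta/p}$ as a chart. In this chart the flat area form is the standard one. The surface is now a smooth torus with a smooth area form. By Moser's theorem \cite{Mos}, we may identify it smoothly with $\T^2$ endowed with Lebesgue measure.

Near a marked point, $T$ is the time-one map of the Hamiltonian $\frac12(\log\lambda)\,r^2\sin2\vartheta$. In the above chart this function is homogeneous of degree two and smooth away from the origin, so its Hamiltonian field is Lipschitz. Cut off these Hamiltonians smoothly, and let $T_0$ be the time-one map of their sum.

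The map $T_1:=T\circ T_0^{-1}$ is the identity near the marked points. It is therefore a smooth area-preserving diffeomorphism homotopic to the identity. Such a map is smoothly isotopic to the identity \cite{FM}, and by Moser's argument the isotopy can be taken area-preserving.

Run the flow leading to $T_0$ during $[0,1/2]$ and the isotopy leading to $T_1$ during $[1/2,1]$, reparametrized so that both are stationary near the endpoints. This defines a time-periodic, Lipschitz, divergence-free field with period map $T$. Its spatial mean is a smooth function of time. Composing the flow with a smooth, time-periodic translation which vanishes at integer times, we make this mean constant. Then (A1) holds with $\psi\equiv1$.

\medskip
\emph{Step 3: conclusion.} Let $F$ be the baker map of $T$. Lift its rectangles to $\R^2\times\{0\}$ and define $\Phi$ by the flow of $b=(u,1)$. Then (A2) and (A3)(ii) are immediate. Near a marked point, both the flat coordinates and the Hamiltonian flow are homogeneous of degree one and smooth away from that point. Their derivatives of order $i\ge1$ are thus $O(r^{1-i})$, which gives (A3)(i).

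Theorem \ref{Tmain} and Proposition \ref{Pdet} now apply. If $e\cdot\Deff^0e=0$ for a unit vector $e$, then by Proposition \ref{Pdet}(iii) the displacement $z$ of each of the three fixed points satisfies $e\cdot z=e\cdot\bar u$. This contradicts their non-collinearity.
\end{proof}

\subsection{The advection--diffusion equation}
We state the analytic consequences for the steady flow.

\begin{corollary}
Let $u$ and $d_0$ be as in Theorem \ref{T3D}.
\begin{enumerate}
\item[(i)] For $g\in C_b(\R^3)$, let $\theta^{\varepsilon,\kappa}$ be the bounded solution of
$$\partial_t\theta=\varepsilon^{-1}u(x/\varepsilon)\cdot\nabla\theta+\kappa\Delta\theta\,,\qquad\theta(\cdot,0)=g\,.$$
Then $\lim_{\kappa\to0}\lim_{\varepsilon\to0}\theta^{\varepsilon,\kappa}(x,t)=(\mathrm{e}^{d_0t\Delta}g)(x)$ for all $x\in\R^3$ and $t\ge0$.
\item[(ii)] Let $e$ be a unit vector, and let $\theta^\kappa$ solve $u\cdot\nabla\theta+\kappa\Delta\theta=0$ with $\theta^\kappa(x)-e\cdot x$ periodic. Then
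$$\lim_{\kappa\to0}\,\kappa\int_{\T^3}|\nabla\theta^\kappa|^2\,\D x\,=\,d_0\,>\,0\,.$$
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\theta^{\varepsilon,\kappa}(x,t)=\mathbb{E}[g(\varepsilon X^\kappa(t/\varepsilon^2))]$, where $X^\kappa(0)=x/\varepsilon$. By the classical CLT, this tends to $(\mathrm{e}^{d(\kappa)t\Delta}g)(x)$ as $\varepsilon\to0$. So (i) follows from Theorem \ref{T3D}. In (ii), $\theta^\kappa=e\cdot x+\beta$ up to a constant, and by \eqref{Dkappa} the quantity under the limit equals $d(\kappa)$.
\end{proof}

\begin{remark}
The flows above are constructed so that their invariant foliations are smooth away from finitely many curves, and Proposition \ref{Pstable} uses this. The results therefore do not cover the particular flows with mixed phase space that are studied numerically in \cite{BCVV,WXZ}. We also do not know whether the planar field in Theorem \ref{T2D} can be taken smooth.
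\end{remark}

\begin{thebibliography}{99}
\bibitem{AV} S. Armstrong and V. Vicol. Anomalous diffusion by fractal homogenization. \emph{Ann. PDE} 11, 2025.
\bibitem{AM} M. Avellaneda and A. J. Majda. An integral representation and bounds on the effective diffusivity in passive advection by laminar and turbulent flows. \emph{Comm. Math. Phys.} 138, 1991.
\bibitem{BLP} A. Bensoussan, J.-L. Lions and G. Papanicolaou. \emph{Asymptotic Analysis for Periodic Structures}. North-Holland, 1978.
\bibitem{BH} M. Bestvina and M. Handel. Train-tracks for surface homeomorphisms. \emph{Topology} 34, 1995.
\bibitem{Bha} R. Bhattacharya. A central limit theorem for diffusions with periodic coefficients. \emph{Ann. Probab.} 13, 1985.
\bibitem{BCVV} L. Biferale, A. Crisanti, M. Vergassola and A. Vulpiani. Eddy diffusivities in scalar transport. \emph{Phys. Fluids} 7, 1995.
\bibitem{BKL} M. Blank, G. Keller and C. Liverani. Ruelle--Perron--Frobenius spectrum for Anosov maps. \emph{Nonlinearity} 15, 2002.
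\bibitem{BZ} G. Burde and H. Zieschang. \emph{Knots}. De Gruyter, 1985.
\bibitem{CIN} W. Cooperman, G. Iyer and J. Nolen. Residual diffusivity for expanding Bernoulli maps. Preprint, 2025.
\bibitem{CDE} M. Coti Zelati, M. G. Delgadino and T. M. Elgindi. On the relation between enhanced dissipation timescales and mixing rates. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem{Dun} W. D. Dunbar. Geometric orbifolds. \emph{Rev. Mat. Univ. Complut. Madrid} 1, 1988.
\bibitem{DZ} S. Dyatlov and M. Zworski. Stochastic stability of Pollicott--Ruelle resonances. \emph{Nonlinearity} 28, 2015.
\bibitem{ELM} T. M. Elgindi, K. Liss and J. C. Mattingly. Optimal enhanced dissipation and mixing for a time-periodic, Lipschitz velocity field on $\T^2$. \emph{Duke Math. J.} 174, 2025.
\bibitem{FP} A. Fannjiang and G. Papanicolaou. Convection enhanced diffusion for periodic flows. \emph{SIAM J. Appl. Math.} 54, 1994.
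\bibitem{FM} B. Farb and D. Margalit. \emph{A Primer on Mapping Class Groups}. Princeton University Press, 2012.
\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru. \emph{Travaux de Thurston sur les surfaces}. Ast\'erisque 66--67, 1979.
\bibitem{FI} Y. Feng and G. Iyer. Dissipation enhancement by mixing. \emph{Nonlinearity} 32, 2019.
\bibitem{Kat} A. Katok. Bernoulli diffeomorphisms on surfaces. \emph{Ann. of Math.} 110, 1979.
\bibitem{Kor} L. Koralov. Random perturbations of 2-dimensional Hamiltonian flows. \emph{Probab. Theory Related Fields} 129, 2004.
\bibitem{LM} J. Llibre and R. S. MacKay. Rotation vectors and entropy for homeomorphisms of the torus isotopic to the identity. \emph{Ergodic Theory Dynam. Systems} 11, 1991.
\bibitem{Mac} R. S. MacKay. A steady mixing flow with no-slip boundaries. In \emph{Chaos, Complexity and Transport}. World Scientific, 2008.
\bibitem{MK} A. J. Majda and P. R. Kramer. Simplified models for turbulent diffusion: theory, numerical modelling, and physical phenomena. \emph{Phys. Rep.} 314, 1999.
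\bibitem{Mos} J. Moser. On the volume elements on a manifold. \emph{Trans. Amer. Math. Soc.} 120, 1965.
\bibitem{PT} J. F. Plante and W. P. Thurston. Anosov flows and the fundamental group. \emph{Topology} 11, 1972.
\bibitem{SV} N. Sandri\'c and I. Valenti\'c. A CLT for degenerate diffusions with periodic coefficients, and application to homogenization of linear PDEs. arXiv:2102.04935, 2021.
\bibitem{WXZ} Z. Wang, J. Xin and Z. Zhang. Computing effective diffusivity of chaotic and stochastic flows using structure-preserving schemes. \emph{SIAM J. Numer. Anal.} 56, 2018.
\bibitem{Zwe} R. Zweim\"uller. Mixing limit theorems for ergodic transformations. \emph{J. Theoret. Probab.} 20, 2007.
\end{thebibliography}

\end{document}
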